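\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\TT}{\mathbb T}
\newcommand{\II}{\mathrm{II}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\vp}{\varphi}
\newcommand{\ve}{\varepsilon}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\dist}{\operatorname{dist}}
\parskip=\smallskipamount

\begin{document}
\title[Lower bounds on curved hypersurfaces]
{Lower bounds for toral eigenfunctions on curved hypersurfaces in every dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

Let $M$ be a compact Riemannian manifold and $\Sigma\subset M$ a smooth
hypersurface. By the work of Burq, G\'erard and Tzvetkov \cite{BGT} and of Hu
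\cite{H}, the restriction to $\Sigma$ of a normalized Laplace eigenfunction of
frequency $\lambda$ has $L^2$-norm $O(\lambda^{1/4})$, and $O(\lambda^{1/6})$
when the second fundamental form is definite. There is no general bound from
below, since eigenfunctions of arbitrarily high frequency may vanish on $\Sigma$.

On the torus $\TT^d=\R^d/\Z^d$ an eigenfunction has the form
\[
 \vp(x)=\sum_{\xi\in\Z^d,\ |\xi|=\lambda}a_\xi\, e(\xi\cdot x),
 \qquad e(t)=e^{2\pi it}.
\]
Bourgain and Rudnick \cite{BR2} proved for $d=2,3$, and conjectured for all $d$,
that if $\Sigma$ is real analytic with nowhere vanishing curvature, then
\begin{equation}\label{conj}
 c_\Sigma\|\vp\|_2\le \|\vp\|_{L^2(\Sigma)}\le C_\Sigma\|\vp\|_2
\end{equation}
for all large $\lambda$. The upper bound has recently been established, by
Demeter \cite{D} for the paraboloid in dimension four, and by Gao, Zhang and
Zhang \cite{GZZ} for all $d$ and all smooth compact $\Sigma$ with nowhere
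vanishing Gauss--Kronecker curvature.

The lower bound for $d\ge4$ has remained open, see \cite[\S2.2]{BGSZ}. For closed
$\Sigma$, Hezari and Rivi\`ere \cite{HR} obtained it along a density one
subsequence of any orthonormal basis. For an arbitrary eigenfunction of high
frequency, the best results we know of are that the restriction to a curved
analytic $\Sigma$ does not vanish identically \cite{BR1}, and has supremum at
least $e^{-C\lambda}\|\vp\|_2$ \cite{BR2}. We prove the conjectured lower bound
up to an arbitrarily small power of $\lambda$.

\medskip\noindent
{\bf Main Theorem.} {\sl Let $d\ge3$ and let $\Sigma\subset\TT^d$ be a smooth
hypersurface whose Gauss--Kronecker curvature is nonzero at some point. For every
$\ve>0$ there is $\lambda_0=\lambda_0(\Sigma,\ve)$ such that every eigenfunction
$\vp$ of frequency $\lambda>\lambda_0$ satisfies
\begin{equation}\label{main}
 \|\vp\|_{L^2(\Sigma)}\ge\lambda^{-\ve}\|\vp\|_2 .
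\end{equation}}

The hypersurface may be an arbitrarily small piece, of any signature, and need
not be analytic. Together with \cite{GZZ} this shows that
$\|\vp\|_{L^2(\Sigma)}=\lambda^{o(1)}\|\vp\|_2$ on every compact curved
hypersurface. We do not remove the factor $\lambda^{-\ve}$, so the lower bound in
\eqref{conj} with a uniform constant is still open for $d\ge4$.

One consequence is that a nodal set cannot even approximate $\Sigma$ to much
better than a wavelength.

\begin{corollary}\label{nodal}
Let $\Sigma$ be as above, $\omega$ a unit vector and $\ve>0$. If $\lambda$ is
large, then for every nonzero eigenfunction $\vp$ of frequency $\lambda$ there is
$x\in\Sigma$ such that $\vp(x+t\omega)\ne0$ for all $|t|\le\lambda^{-1-\ve}$.
\end{corollary}

The functions $\sin 2\pi\lambda x_1$ show that the exponent $-1$ is best possible.

On the way to the Main Theorem we show that an eigenfunction which is small on
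$\Sigma$ has frequencies in all directions.

\begin{theorem}\label{caps}
Let $\Sigma$ be as above. There are $c,C>0$ such that if $\|\vp\|_2=1$ and
$B\subset S^{d-1}$ is a cap of radius $r\le1$, then
\[
 \sum_{\xi/\lambda\in B}|a_\xi|^2\ \ge\ c\,r^{d-1}
 -Cr^{-C}\big(\|\vp\|_{L^2(\Sigma)}+\lambda^{-1/(9d)}\big).
\]
In particular, the lower bound in \eqref{conj} holds for the eigenfunctions with
no frequency direction in a given cap.
\end{theorem}

Let us describe the method. In \cite{BR2} the restriction norm is expanded as a
double sum over the frequencies. For $d\ge4$ there may be $\lambda^{d-2}$
frequencies, while the Fourier transform of surface measure decays only like
$\lambda^{-(d-1)/2}$. We do not estimate that sum, and argue geometrically.

If $\vp$ is small on $\Sigma$, then its wave packet along a line crossing
$\Sigma$ must cancel its packet along the reflected line. Packets along lines
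which differ by a lattice vector agree. So the packets are related by any
composition of reflections and lattice translations, which we call a \emph{word},
with a phase given by the signed length of the path. We look for a word which
moves a small ball of lines by a little more than $1/\lambda$. Such a word
returns each packet essentially to itself, multiplied by a non-constant phase.
The packets in that ball must then be small, against Theorem~\ref{caps}.

Iterated commutators of two words at distance $\delta$ from the identity reach
the scale $1/\lambda$ in boundedly many steps, if $\delta$ is a small negative
power of $\lambda$. This use of commutators goes back to Zassenhaus, and is
familiar from the Solovay--Kitaev algorithm \cite{DN} and from Ghys's work on
groups of diffeomorphisms \cite{G}. The main difficulty is to find the first two
words, since reflections and translations are both far from the identity. In
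Sections \ref{sec:chain} and \ref{sec:tang} we construct a word which carries a
family of parallel lines to a family having a cubic contact with the set of
tangent lines of $\Sigma$. Near that contact, in suitably rescaled coordinates, a
grazing reflection is a bounded map, while translation by a well chosen lattice
vector is close to the identity. It is the cubic order of the contact which lets
Minkowski's theorem supply this vector with a power to spare (Section
\ref{sec:words}).

We use Gaussian wave packets in the manner of \cite{CF}, the square root form of
the billiard map at glancing, which is classical \cite{M}, and elementary facts
on degenerate critical points \cite{AGV}. Invariance under integer translations
is also the starting point of \cite{GZZ}, where it is exploited by averaging.

\section{Wave Packets and Reflections}\label{sec:packets}

Put $n=d-1$, $S=S^{d-1}$, $h=1/(2\pi\lambda)$ and $\hat\xi=\xi/\lambda$, and
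assume $\|\vp\|_2=1$. We replace $\Sigma$ by a small open piece, lifted to
$\R^d$, whose unit normal $\nu$ is a diffeomorphism onto a small open subset of
$S$. Its second fundamental form $\II$ is then nondegenerate. For $x\in\Sigma$
let
\[
 R_x\omega=\omega-2(\omega\cdot\nu(x))\nu(x).
\]
Convergence of smooth functions, and the symbol $o(1)$ applied to them, will
refer to all derivatives on compact sets.

\subsection{Words and routes}
Let $\mathcal L$ be the symplectic manifold of oriented lines in $\R^d$, and
$\mathcal L_\omega\simeq\omega^\perp$ the set of lines of direction $\omega$. A
line of direction $\omega$ which crosses a hypersurface $\Gamma$ transversally at
$x$ defines the covector $\omega|_{T_x\Gamma}$. This gives local symplectic
coordinates with values in $T^*\Gamma$, and the symplectic measure is
$d\ell=|\omega\cdot\nu_\Gamma(x)|\,dx\,d\omega$. When $\Gamma$ is a hyperplane we
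write these coordinates as $(y,\eta)\in\R^n\times\R^n$.

Reflection in $\Gamma$ keeps the covector, so it is symplectic. A \emph{word} is
a composition of transversal reflections in translates $\Sigma+k$, $k\in\Z^d$,
and of translations by vectors of $\Z^d$, regarded as a local diffeomorphism of
$\mathcal L$. Lines pass freely through the other translates of $\Sigma$, and the
next reflection point may lie ahead of the previous one or behind it.

A \emph{route} is a sequence of directions $\omega_0,\dots,\omega_m$ and points
$x_1,\dots,x_m\in\Sigma$, $m\ge1$, with
$\omega_i=R_{x_i}\omega_{i-1}\neq\omega_{i-1}$.

\begin{lemma}\label{routes}
{\rm(i)} Any two directions are joined by a route of bounded length, with points
in a fixed compact subset of $\Sigma$ and with $|\omega_i-\omega_{i-1}|\gg1$.

{\rm(ii)} Given $x_*\in\Sigma$ and $\zeta\in S$, there is a family of routes from
$\zeta$ to $\omega$ which depends continuously on $\omega$ in the hemisphere
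$D=\{\omega:\omega\cdot\nu(x_*)\ge0\}$.
\end{lemma}

\begin{proof}
Fix a small $c>0$. For $\omega\in\pm D$ let $x$ be the point whose normal is
parallel to $\nu(x_*)\pm c\omega$. Then $|\omega\cdot\nu(x)|\gg1$. If $\omega'$
is close to $\omega$, the vector $\omega'-R_x\omega$ is almost parallel to
$\nu(x)$. It is therefore normal to $\Sigma$ at a point $x'$ near $x$, and
$R_{x'}R_x\omega=\omega'$. For $\omega\in D$ this route is continuous in
$(\omega,\omega')$. Cutting an arc into short steps gives (i). For (ii), join
$\zeta$ to $\nu(x_*)$, and cut the meridian from $\nu(x_*)$ to $\omega$ into a
fixed number of equal steps.
\end{proof}

\subsection{Wave packets}
For $\omega,\omega'\in S$ let $p_\omega(\omega')\in\omega^\perp$ be the vector of
length $|\omega'-\omega|$ pointing along the projection of $\omega'$ (any such
vector if $\omega'=-\omega$). For a complex symmetric form $Z$ on $\omega^\perp$
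with $\im Z<0$ let $G_Z(p)=c_Ze^{-iZp\cdot p/2}$, where $c_Z>0$ is such that
$\|G_Z\|_2=1$. Define
\[
 \Phi(x,\omega,Z)=h^{-n/4}\sum_\xi a_\xi\,e(\xi\cdot x)\,
 G_Z\big(p_\omega(\hat\xi)/\sqrt h\big).
\]
As a function of $x$ this is an eigenfunction of frequency $\lambda$. Since
$\hat\xi\cdot\omega=1-\frac12|p_\omega(\hat\xi)|^2$, we have for $k\in\Z^d$ and
$t\in\R$ the exact identities
\begin{equation}\label{flight}
 \Phi(x+k,\omega,Z)=\Phi(x,\omega,Z),\qquad
 \Phi(x+t\omega,\omega,Z-t)=e^{it/h}\Phi(x,\omega,Z).
\end{equation}
We associate with $(x,\omega,Z)$ the complex Lagrangian subspace
$\Lambda_Z=\{\dot x=-Z\dot\omega\}$ of variations of the line, where
$\dot x,\dot\omega\perp\omega$ are the variations of the base point and of the
direction. The two sides of the second identity have the same $\Lambda_Z$.

Below, $K\ge1$ is a parameter which is at most a small power of $\lambda$. A
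smooth function is \emph{tame} if its derivatives of each order $k\ge0$ are
$O(K^{C_k})$. A form $Z$ is tame if $Z$ and $(\im Z)^{-1}$ are. An exponent $C$
in a conclusion depends on $d$ and on the exponents in the hypotheses, but not on
the implied constants. The same applies to the words ``small power''.

We consider sets $\Omega$ of lines which cross a compact piece $\Gamma$ of
$\Sigma$, or of a hyperplane, at angles $\gg K^{-C}$, and we take the crossing
point as base point $x$. Data on $\Omega$ are always supposed to be defined, with
the stated bounds, on a neighborhood of $\Omega$ of width $\gg K^{-C}$.

Let $L=\lambda^{1/(8d)}$. Call $\xi$ \emph{crowded} if there is another lattice
point of length $\lambda$ within distance $L$ of it, and put
\[
 \rho=\sum_{\xi\text{ crowded}}|a_\xi|^2,\qquad
 \mu=\sum_\xi|a_\xi|^2\delta_{\hat\xi}.
\]

\begin{lemma}\label{orth}
Suppose that the functions $c_\xi(x,\omega)$ satisfy on $\Omega$
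\begin{equation}\label{amp}
 |\partial_x^\alpha c_\xi|\ll_N K^Ch^{-n/4}
 \Big(1+\frac{|\hat\xi-\omega|}{K^C\sqrt h}\Big)^{-N}
\end{equation}
for $|\alpha|\le d+1$ and all $N$. Then
$\|\sum a_\xi c_\xi e(\xi\cdot x)\|_{L^2(\Omega)}\ll K^C$. Moreover, if $Z$ is
tame and $\Xi$ is a tame function supported in $\Omega$, then
\begin{equation}\label{average}
 \int\Xi\,|\Phi(x,\omega,Z)|^2\,d\ell
 =\int_S\Big(\int_{\mathcal L_\omega}\Xi\Big)d\mu(\omega)
 +O\big(K^C(\rho+L^{-1})\big).
\end{equation}
\end{lemma}

\begin{proof}
Expand the square, against a tame weight. Terms with $|\hat\xi-\omega|>h^{1/3}$
are negligible. For two of the remaining frequencies, $\xi-\xi'$ makes an angle
$O(h^{1/3})$ with $\omega^\perp$, so its component tangent to $\Gamma$ is
$\gg K^{-C}|\xi-\xi'|$. Integrating by parts $d+1$ times in $x$, and then
integrating in $\omega$, we bound an off-diagonal term by
$K^C|a_\xi a_{\xi'}||\xi-\xi'|^{-d-1}$. By Schur's test the pairs with
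$|\xi-\xi'|\le L$ contribute $O(K^C\rho)$, and the others $O(K^C/L)$. The
diagonal is $O(K^C)$, which proves the first claim. The coefficients of $\Phi$
satisfy \eqref{amp}, and their squared moduli are approximate identities in
$\omega$. So in this case the diagonal gives the main term of \eqref{average},
with an error $O(K^C\sqrt h)$.
\end{proof}

\subsection{The reflection law}

\begin{lemma}\label{reflect}
Let the lines of $\Omega$ cross $\Sigma$, and let $Z$ be tame. Put
$\omega'=R_x\omega$, and let $\Lambda_{Z'}$ be the image of $\Lambda_Z$ under the
differential of the reflection. There is a tame function $\alpha$ with
$|\alpha|=1$ such that
\[
 \big\|\Phi(x,\omega,Z)-\alpha\,\Phi(x,\omega',Z')\big\|_{L^2(\Omega)}
 \ll K^C\big(\|\vp\|_{L^2(\Sigma)}+\sqrt h\big).
\]
\end{lemma}

\begin{proof}
Write $\Sigma$ near $x$ as $X(y)=x+y+\phi(y)\nu$, $y\in T_x\Sigma$, so that
$\phi''(0)=\II$. Let $P:\omega^\perp\to T_x\Sigma$ and
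$P':\omega'^\perp\to T_x\Sigma$ be the orthogonal projections. Define $Q$, with
$\im Q>0$, by the first of the equations
\begin{equation}\label{ZZ}
 Z=P^T\big(Q+(\omega\cdot\nu)\II\big)^{-1}P,\qquad
 Z'=P'^T\big(Q+(\omega'\cdot\nu)\II\big)^{-1}P'.
\end{equation}
A variation of the line has $\dot x=P^T\dot y$ and changes the covector by
$P\dot\omega+(\omega\cdot\nu)\II\dot y$. Thus in the coordinates $T^*\Sigma$ the
space $\Lambda_Z$ is the graph of $-Q$. Reflection is the identity in these
coordinates, so the second equation in \eqref{ZZ} holds as well.

With a fixed cutoff $\chi$ equal to $1$ near $0$, consider
\[
 I(\ell)=h^{-3n/4}\int\chi(y)\,\vp(X(y))\,
 e^{i(-\omega\cdot y+Qy\cdot y/2)/h}\,dy .
\]
This is $h^{-n/2}$ times the pairing of $\vp|_\Sigma$ with a Gaussian packet. Two
of these packets, at distance $t$ in $T^*\Sigma$, have inner product
$O_N(K^C(1+t/(K^C\sqrt h))^{-N})$, by Gaussian decay and integration by parts.
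Schur's test gives
\begin{equation}\label{bessel}
 \|I\|_{L^2(\Omega)}\ll K^C\|\vp\|_{L^2(\Sigma)}.
\end{equation}
On the other hand $I=h^{-n/4}\sum a_\xi e(\xi\cdot x)J_\xi$, where
\[
 J_\xi=\int\chi(\sqrt hz)\exp i\Big(q\cdot z+\tfrac12Qz\cdot z
 +(\hat\xi\cdot\nu)\frac{\phi(\sqrt hz)}h\Big)dz
\]
and $\sqrt h\,q$ is the tangential component of $\hat\xi-\omega$. This is a
Fourier transform, which decays rapidly for $|q|>K^C$. Hence only the $\hat\xi$
within $h^{1/3}$ of $\omega$ or of $\omega'$ matter. Near $\omega$ write
$p_\omega(\hat\xi)=\sqrt h\,p$. Then
\[
 q=Pp+O(\sqrt h|p|^2),\quad
 \hat\xi\cdot\nu=\omega\cdot\nu+O(\sqrt h|p|),\quad
 \frac{\phi(\sqrt hz)}h=\tfrac12\II(z,z)+O(\sqrt h|z|^3).
\]
Evaluating the Gaussian integral we get $J_\xi=c\,G_Z(p)+\sqrt h\,r_\xi$, where
$c^{\pm1}$ are tame and $h^{-n/4}r_\xi$ satisfies \eqref{amp}. The same holds
near $\omega'$, with $Z'$ and a factor $c'$. As $|\det P|=|\det P'|$,
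Plancherel's theorem gives $|c|=|c'|$. By Lemma~\ref{orth},
\[
 \big\|I-c\,\Phi(x,\omega,Z)-c'\Phi(x,\omega',Z')\big\|_{L^2(\Omega)}
 \ll K^C\sqrt h .
\]
In view of \eqref{bessel} we may take $\alpha=-c'/c$.
\end{proof}

\section{Distribution of the Frequencies}\label{sec:caps}

We need two known inequalities for eigenfunctions $u$ of frequency $\lambda$ on
$\TT^d$. Connes \cite{C} proved that for every nonempty open set $U$
\begin{equation}\label{connes}
 \|u\|_2\ll_U\|u\|_{L^2(U)}
\end{equation}
(see also \cite{BGSZ}), and Bourgain \cite{B} proved that
\begin{equation}\label{moment}
 \|u\|_{2d/(d-1)}\ll_\ve\lambda^\ve\|u\|_2\qquad\text{for all }\ve>0 .
\end{equation}
Put
\[
 \kappa=\|\vp\|_{L^2(\Sigma)}+\lambda^{-1/(9d)}.
\]
In both of our theorems we may assume $\kappa\le1$.

\begin{lemma}\label{crowded}
We have $\rho\ll\kappa$. Hence the error in \eqref{average} is $O(K^C\kappa)$.
\end{lemma}

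\begin{proof}
Let $\mathcal N$ be the set of $\omega\in S$ with
$|\omega\cdot k|\le\lambda^{-1/4}$ for some $k\in\Z^d$, $0<|k|\le L$. Its measure
is $\ll L^d\lambda^{-1/4}=\lambda^{-1/8}$. If $\xi$ is crowded, then
$2\xi\cdot k=-|k|^2$ for such a $k$, so $\mathcal N$ contains the cap of radius
$\lambda^{-1/3}$ about $\hat\xi$. By Parseval,
\[
 \rho\ll\int_{\mathcal N}\|\Phi(\cdot,\omega,-i)\|_2^2\,d\omega .
\]
Cover $S$ by finitely many small caps. For each of them there are a compact piece
$\Sigma_0\subset\Sigma$ on which $|\omega\cdot\nu|\gg1$, and a ball $U$ contained
in $\Sigma_0+[-1,1]\omega$, for all $\omega$ in the cap. By \eqref{connes} and
\eqref{flight},
\[
 \|\Phi(\cdot,\omega,-i)\|_2^2\ll
 \int_{-1}^1\int_{\Sigma_0}|\Phi(x,\omega,t-i)|^2\,dx\,dt .
\]
Lemma~\ref{reflect} with $K=1$ now gives
\begin{equation}\label{rho}
 \rho\ll\kappa^2+\int_S\int_{\Sigma(\omega')}
 \sup_{Z\in\mathcal K}|\Phi(x,\omega',Z)|^2\,dx\,d\omega' .
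\end{equation}
Here $\mathcal K$ is a fixed compact set of forms, and $\Sigma(\omega')$ consists
of points $x$ with $|\omega'\cdot\nu(x)|\gg1$ and $R_x\omega'\in\mathcal N$. On
such points $x\mapsto R_x\omega'$ is injective with Jacobian $\gg1$, so
$\Sigma(\omega')$ has area $\ll\lambda^{-1/8}$.

Since $\Phi/c_Z$ is holomorphic in $Z$, the mean value inequality and
\eqref{flight} bound the supremum in \eqref{rho} by a multiple of
\[
 \int_{\mathcal K'}\int_0^1|\Phi(x+t\omega',\omega',Z)|^2\,dt\,dZ,
\]
with a larger compact set $\mathcal K'$. The points $x+t\omega'$ fill a set of
volume $\ll\lambda^{-1/8}$. By H\"older's inequality and \eqref{moment}, the
integral in \eqref{rho} is
\[
 \ll\lambda^{-1/(8d)+\ve}\int_S\int_{\mathcal K'}
 \|\Phi(\cdot,\omega',Z)\|_2^2\,dZ\,d\omega'\ll\lambda^{-1/(9d)}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{caps}]
We may assume that $r$ is small, and that $1/r$ is at most a small power of
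$\lambda$, as the claim is otherwise empty. Some cap $B(\omega_0,r)$ has
$\mu$-measure $\gg r^n$. Join $\omega_0$ to the center of $B$ by a route as in
Lemma~\ref{routes}(i). Let $\Xi$ be a bump function on the lines crossing
$\Sigma$, equal to $1$ where $|x-x_i|,|\omega-\omega_{i-1}|\le r$ and supported
where both are at most $2r$. Apply Lemma~\ref{reflect} with $Z=-i$, and evaluate
the two resulting integrals by \eqref{average} with $K=1/r$. This gives
\[
 r^n\mu\big(B(\omega_{i-1},r)\big)\ll
 r^n\mu\big(B(\omega_i,Cr)\big)+r^{-C}\kappa .
\]
Iterating along the route, and starting with a smaller multiple of $r$, we obtain
the theorem.
\end{proof}

\section{A Chain of Grazing Reflections}\label{sec:chain}

This section and the next two are purely geometric. Suppose that a function has
a critical point at which the Hessian has a one-dimensional kernel. Solving the
critical point equations in a complementary set of variables leaves a
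\emph{reduced function} of one variable $u$. We say that the critical point has
\emph{type $A_k$} if the reduced function is
$\mathrm{const}+cu^{k+1}+O(u^{k+2})$ with $c\ne0$.

Call $(x,\omega)$ \emph{regular} if $\omega\in T_x\Sigma$ and
$\II_x(\omega,\omega)\ne0$. The orthogonal projection
$\pi:\Sigma\to\omega^\perp$ then has a fold near $x$, along
$\{\omega\cdot\nu=0\}$. The image of the fold is a hypersurface
$\Sigma_\omega\subset\omega^\perp$, the \emph{outline} of $\Sigma$. Its Gauss map
is the restriction of $\nu$ to the fold, so it has nonzero curvature.

\begin{lemma}\label{chain}
Let $\Gamma\subset\R^n$, $n\ge2$, be a hypersurface with unit normal $\nu$ and
nondegenerate second fundamental form $A$. Let $\mathcal U$ be an open dense set
of directions in $\R^n$. There are $a,\beta\in\R^n$ such that, with
\begin{gather*}
 f(z_1,z_2)=\tfrac12|z_1-z_2-a|^2-\beta\cdot z_1,\\
 F=f(z_1,z_2)+\tfrac12|z_2-z_3|^2-f(z_4,z_3),
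\end{gather*}
the restriction of $F$ to $\Gamma^4$ has a critical point of type $A_3$ with the
following properties.

{\rm(i)} The four gradients $\nabla_{z_i}F\in\R^n$ are nonzero.

{\rm(ii)} The first and fourth components of a kernel vector are equal to a
vector $e$ with $A(e,e)\ne0$ and with direction in $\mathcal U$.
\end{lemma}

\begin{proof}
\emph{Step 1.} Consider on $\Gamma$ the function
\[
 g(z)=\tfrac12(a\cdot\nu(z))^2-\beta\cdot z .
\]
We claim that for $(z,e)$ in a nonempty open subset of $T\Gamma$, with
$A(e,e)\neq0$, one can choose $a,\beta$ so that $g$ has type $A_2$ at $z$ with
kernel $\R e$.

Suppose first that the cubic form $A_1=\nabla A$ is not identically zero. Take
any $(z,e)$ with $A(e,e)A_1(e,e,e)\ne0$, and write $\Gamma$ over its tangent
plane as the graph of $\phi(y)=\frac12A(y,y)+\frac16A_1(y,y,y)+\cdots$. With
$a=e$ and $\beta=A(e,e)\nu(z)$ we have, up to a constant,
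\[
 g=\tfrac12\big(A(e,y)+\tfrac12A_1(e,y,y)\big)^2-A(e,e)\phi(y)+O(|y|^4).
\]
The Hessian $Ae\otimes Ae-A(e,e)A$ has kernel $\R e$, and the cubic term at $y=e$
is $\frac13A(e,e)A_1(e,e,e)\ne0$.

If $\nabla A\equiv0$, the eigenspaces of $A$ are parallel. The Gauss equation then
forces the product of two distinct principal curvatures to vanish. So they are
all equal, and $\Gamma$ is part of a sphere, which we may take to be the unit
sphere. Given $z$ and a unit tangent vector $e$, put $a=(z-e)/\sqrt2$ and
$\beta=-e/2$. At $z\cos t+e\sin t$ we find
\[
 g=\tfrac14-\tfrac14\sin2t+\tfrac12\sin t=\tfrac14+\tfrac14t^3+O(t^5).
\]
In the directions $y\perp z,e$ the function $g$ is even, and equals
$\frac14-\frac14|y|^2$ when $t=0$. This proves the claim.

As $A$ is nondegenerate, the vectors $e$ so obtained fill an open subset of
$\R^n$. We choose one with direction in $\mathcal U$.

\emph{Step 2.} The tangential part of $\beta$ controls $dg(z)$. Its normal part
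adds multiples of $A$ to the Hessian, and this moves the zero eigenvalue because
$A(e,e)\ne0$. Hence after any $C^3$-small perturbation of $g$, a small change of
$\beta$ restores a critical point of type $A_2$ at the same $z$, with a nearby
kernel. In particular we may assume $a\cdot\nu(z)\ne0$.

Now form $f$ with $ta$ and $t^2\beta$ in place of $a$ and $\beta$, where $t>0$ is
small. For fixed $z_1$, the point of $\Gamma$ nearest to $z_1-ta$ is a
nondegenerate critical point in $z_2$, and the critical value is
\[
 \tfrac12\dist(z_1-ta,\Gamma)^2-t^2\beta\cdot z_1=t^2\big(g(z_1)+o(1)\big).
\]
After adjusting $\beta$, then, $f$ has a critical point $(z_1,z_2)$ of type $A_2$
on $\Gamma^2$. Both components of its kernel vector are close to $e$, and we
rename the first one $e$. Both gradients $\nabla_{z_i}f$ equal
$\pm t(a\cdot\nu)\nu+O(t^2)\ne0$.

\emph{Step 3.} The point $(z_1,z_2,z_2,z_1)$ is critical for $F$ and satisfies
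(i). By the splitting lemma there are coordinates on $\Gamma^2$ in which
$f=\mathrm{const}+\frac13s^3+q(v,v)$, with $q$ nondegenerate. Let $(z_1,z_2)$ and
$(z_4,z_3)$ have coordinates $(s,v)=(u\pm u_1,v_+\pm v_-)$. Give $u$ the weight
$1$ and $u_1,v_+,v_-$ the weight $2$. Up to terms of weight at least $5$,
\[
 F=2u^2u_1+4q(v_+,v_-)+N(u_1,v_-),
\]
where the quadratic form $N$ comes from $\frac12|z_2-z_3|^2$. We have $N(1,0)>0$,
since the second component of the kernel of $f$ is nonzero. So the Hessian in
$(u_1,v_+,v_-)$ is nondegenerate, and the reduced function is
$-u^4/N(1,0)+O(u^5)$. The kernel is the $u$-direction, which gives (ii).
\end{proof}

Let $\mathbb P$ be the manifold of pairs $(\zeta,\R e)$, where $\zeta\in S$ and
$0\ne e\perp\zeta$.

\begin{proposition}\label{cusp}
Let $\mathcal R\subset\mathbb P$ be open and of full measure. There are a word
$w_1$, a line sent by $w_1$ to a line of direction $\zeta_0$, and a unit vector
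$e$ with $(\zeta_0,\R e)\in\mathcal R$, with the following property. Write the
projection to $\zeta_0^\perp$ of the outgoing direction as $\psi e+\zeta''$, with
$\zeta''\perp e$. Then there are coordinates $(u,\zeta'',\eta)$ centered at the
given line, in which $\eta\in\R^n$ parametrizes the incoming direction, such that
at the origin
\begin{equation}\label{psi}
 \psi=\psi_u=\psi_{uu}=0,\qquad\nabla_{\zeta''}\psi=0,\qquad\psi_{uuu}\ne0,
\end{equation}
and $\nabla_\eta\psi$, $\nabla_\eta\psi_u$ are linearly independent.
\end{proposition}

\begin{proof}
The directions which occur in a regular pair form a nonempty open set. By
Fubini's theorem we can choose such an $\omega$ with rationally independent
coordinates, for which the fiber $\mathcal U$ of $\mathcal R$ is dense. Apply
Lemma~\ref{chain} to $\Gamma=\Sigma_\omega$. Put
$(\epsilon_1,\epsilon_2,\epsilon_3)=(1,1,-1)$ and $(p_1,p_2,p_3)=(a,0,-a)$. By
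Kronecker's theorem there are $k_i=k_i(T)\in\Z^d$ with
\[
 k_i\cdot\omega/T\to\epsilon_i,\qquad\pi k_i\to p_i\qquad(T\to\infty).
\]
Consider on $\Sigma^4$ the function
\[
 \mathcal A=\omega_{\rm in}\cdot x_1+\sum_{i=1}^3\epsilon_i|k_i+x_{i+1}-x_i|
 -\omega_{\rm out}\cdot x_4 ,
\]
where $\omega_{\rm in},\omega_{\rm out}$ are the unit vectors near $\omega$ with
projections $(\eta-\beta)/T$ and $-\beta/T$. When the lengths are expanded, the
terms $\omega\cdot x_i$ cancel, and
\begin{equation}\label{limit}
 T(\mathcal A-\mathrm{const})\to F(\pi x_1,\dots,\pi x_4)+\eta\cdot\pi x_1 .
\end{equation}

Use coordinates $(z,t)\in\Gamma\times\R$ on $\Sigma$ with
$\pi x=z\pm t^2\nu(z)$. By (i), each $t_i=0$ is a nondegenerate critical point of
the limit in \eqref{limit}. So for $\eta=0$ the limit has a critical point of
type $A_3$. The $\eta$-gradient of its reduced function is a curve $z_1(u)$ in
$\Gamma$ with $z_1'(0)=e$. The normal component of $z_1''(0)$ is $A(e,e)\ne0$, so
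$z_1'(0)$ and $z_1''(0)$ are independent. Therefore the first three
$u$-derivatives of the reduced function define a submersion in $(u,\eta)$. It
follows that for large $T$, and a suitable small $\eta$, the function
$\mathcal A$ has a critical point of type $A_3$ with the same independence
property. Fix such a $T$, move the origin of $(u,\eta)$ to this point, and put
$\zeta_0=\omega_{\rm out}$.

Let $\omega_0=\omega_{\rm in}$ and $\omega_4=\omega_{\rm out}$, and for $i=1,2,3$
let $\omega_i$ be the direction of $\epsilon_i(k_i+x_{i+1}-x_i)$. At a critical
point of $\mathcal A$ each $\omega_{i-1}-\omega_i$ is normal to $\Sigma$ at
$x_i$. It is nonzero, because $T(\omega_{i-1}-\omega_i)$ is close to
$\nabla_{z_i}F$. So the critical points describe four transversal reflections, and
these define $w_1$. When $\omega_{\rm out}$ is allowed to vary, the nearby lines
correspond diffeomorphically to the solutions of
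\[
 \partial_u\mathcal A_{\rm red}(u,\eta,\omega_{\rm out})=0 .
\]
The gradient of the left side in $\omega_{\rm out}$ is the projection of
$-x_4'(0)$ to $\zeta_0^\perp$. By (ii) its span is close to $\R e$. Renaming $e$
a unit vector in this span, we have $(\zeta_0,\R e)\in\mathcal R$. Now solve the
equation for the $e$-component of $\omega_{\rm out}$. The solution
$\psi(u,\zeta'',\eta)$ has $\nabla_{\zeta''}\psi=0$ at the origin, and
$\psi(u,0,\eta)$ differs from $\partial_u\mathcal A_{\rm red}(u,\eta,\zeta_0)$ by
a nonvanishing factor. The stated properties follow.
\end{proof}

\section{A Cubic Tangency}\label{sec:tang}

We now steer the lines leaving $w_1$ so that they touch a translate of $\Sigma$
in the right orientation. For a route let $P_i$ be the orthogonal projection onto
$\omega_i^\perp$, and let
\[
 D_i=\big((\omega_{i-1}-\omega_i)\cdot\nu(x_i)\big)\II_{x_i},\qquad
 M=P_0D_1^{-1}P_1\cdots D_m^{-1}P_m .
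\]
Here $D_i^{-1}$ acts on $T_{x_i}\Sigma$ and is zero on the normal. By
transversality $M:\omega_m^\perp\to\omega_0^\perp$ is an isomorphism. Let
$\mathcal R\subset\mathbb P$ be the set of pairs
$(\omega_0,\R M^{-T}\nu(x_*))$, taken over all routes and all $x_*\in\Sigma$ such
that $(x_*,\omega_m)$ is regular.

\begin{lemma}\label{steer}
The set $\mathcal R$ is open and has full measure in $\mathbb P$.
\end{lemma}

\begin{proof}
The pairs $(\omega,\R\nu(x))$ with $\omega\in T_x\Sigma$ form an open set
$\mathcal O\subset\mathbb P$. Those with $(x,\omega)$ regular form an open subset
of full measure in $\mathcal O$. For fixed points $x_1,\dots,x_m$, the map
$(\omega_m,\R e)\mapsto(\omega_0,\R M^{-T}e)$ is a diffeomorphism between open
subsets of $\mathbb P$. So it suffices to show that the images of $\mathcal O$
cover $\mathbb P$, as then countably many of them do.

Fix $\zeta$ and $x_*$, and take the routes of Lemma~\ref{routes}(ii), with
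matrices $M_\omega$, $\omega\in D$. The tangent vector field
$\nu(x_*)-(\nu(x_*)\cdot\omega)\omega$ on $D$ has one zero, which is
nondegenerate, and it equals $\nu(x_*)$ on $\partial D$. Hence the map
\[
 \omega\mapsto M_\omega^{-T}\nu(x_*)/|M_\omega^{-T}\nu(x_*)|
\]
from $\partial D$ to the unit sphere of $\zeta^\perp$ has degree $\pm1$, and is
onto.
\end{proof}

Near a regular pair, the tangent lines of $\Sigma$ form a smooth hypersurface in
$\mathcal L$. By a \emph{tangency function} we mean a defining function of this
hypersurface which is positive on the secant lines.

\begin{proposition}\label{tangency}
There are a word $w$ and a line $\ell_0$ such that $w\ell_0$ is a regular tangent
of a lattice translate of $\Sigma$, with the following property. If $b$ is the
pullback by $w$ of a tangency function, then the restriction of $b$ to the lines
parallel to $\ell_0$ has a critical point of type $A_2$ at $\ell_0$.
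\end{proposition}

\begin{proof}
Take $w_1,\zeta_0,e$ from Proposition~\ref{cusp}, with the set $\mathcal R$ just
defined. There are then a route from $\omega_0=\zeta_0$ to $\omega_m$ and a
regular pair $(x_*,\omega_m)$ such that $M$ maps the tangent plane of the outline
$\Sigma_{\omega_m}$ at $x_*$ to $e^\perp$. Choose lattice vectors
$k_i=T\omega_i+O(1)$, $0\le i\le m$, with a new parameter $T\to\infty$.

Describe a line leaving $w_1$ by its point $y'$ on a fixed hyperplane orthogonal
to $\zeta_0$, and by the projection $\zeta=\psi e+\zeta''$ of its direction. For
small $z\in\omega_m^\perp$ consider the length
\[
 \sum_{i=0}^m|k_i+x_{i+1}-x_i|,\qquad x_0=y',\quad x_{m+1}=x_*+z,
\]
as a function of $x_1,\dots,x_m\in\Sigma$. Up to a constant it converges to
$\sum\omega_i\cdot(x_{i+1}-x_i)$, which has a nondegenerate critical point at the
points of the route. So for large $T$ there is a unique nearby reflected path
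with the given endpoints. Its reflections, following $w_1$, define $w$.

The Hessian of the length is block tridiagonal, with diagonal blocks $D_i+o(1)$
and adjacent blocks $-T^{-1}(P_i+o(1))$. For a variation with $y'$ fixed this
gives inductively $\dot x_i=T^{-1}(D_i^{-1}P_i+o(1))\dot x_{i+1}$, and also
$\dot\zeta=T^{-1}(P_0+o(1))\dot x_1$. Thus, with $t=T^{-m-1}$,
\[
 \zeta=\zeta_T(y')+t\big(Mz+o(1)\big),\qquad\zeta_T\to0 .
\]
The direction of the last segment converges to $\omega_m$. Hence that segment is
tangent to $\Sigma+\sum k_i$ exactly when $z$ lies on a hypersurface, depending
smoothly on $y'$, which converges to the outline. By the choice of the route, the
tangency condition takes the form
\[
 \psi-\zeta_T(y')\cdot e=t\,f_T(s,y'),\qquad
 \text{where}\quad ts=\zeta''-\zeta_T''(y').
\]
Here $f_T$ converges to a function $f(s)$ which has a nondegenerate critical
point at $0$.

In the coordinates $(u,ts,\eta)$ the left side is a function $\psi_T\to\psi$. Up
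to a nonvanishing factor, which does not affect the assertion, we have
\[
 b=\psi_T(u,ts,\eta)-t\,f_T\big(s,y'(u,ts,\eta)\big).
\]
Now $t^{-1}\nabla_sb\to\nabla_{\zeta''}\psi(u,0,\eta)-\nabla f(s)$. By
\eqref{psi} and the implicit function theorem, $b$ has a nondegenerate critical
point $s=s_T(u,\eta)$ in the variable $s$, for $(u,\eta)$ in a fixed neighborhood
of $0$, and $s_T$ has bounded derivatives. The reduced function
$\tilde b(u,\eta)$ therefore converges to $\psi(u,0,\eta)$. By
Proposition~\ref{cusp}, $(\psi,\psi_u,\psi_{uu})$ is a submersion in $(u,\eta)$.
So for large $T$ there is a nearby point at which
$\tilde b=\tilde b_u=\tilde b_{uu}=0$ and $\tilde b_{uuu}\ne0$. This point is the
line $\ell_0$.
\end{proof}

\section{Words Close to the Identity}\label{sec:words}

Fix $w$, $\ell_0$ and $b$ as in Proposition~\ref{tangency}. In coordinates
$(y,\eta)$ centered at $\ell_0$, on a hyperplane orthogonal to its direction
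$\omega_0$, put
\[
 \gamma=\nabla_\eta b(0),\qquad B=\nabla_y^2b(0).
\]
Then $\gamma\ne0$ because $db\neq0$, and $B\ne0$ because it has rank $n-1\ge1$.

\begin{lemma}\label{mink}
For every small $\delta>0$ there are $v\in\Z^d$ with $0<|v|\ll\delta^{-4d}$, and
a line $\ell_v$ in the direction of $v$, at distance $O(\delta)$ from $\ell_0$,
such that
\[
 b(\ell_v)=0,\qquad|\nabla_yb(\ell_v)|\ll\delta^2/|v| .
\]
\end{lemma}

\begin{proof}
Put $\sigma=\delta^{2d}$ and $Q=C\sigma^{-2+1/d}$, so that $Q\sigma^2=C\delta^2$.
Write $v^\perp$ for the projection of $v$ to $\omega_0^\perp$. The convex body
\[
 |v\cdot\omega_0|\le Q,\qquad|v^\perp|\le Q\sigma^2,\qquad
 |\gamma\cdot v^\perp|\le Q\sigma^3
\]
has volume $\gg Q^d\sigma^{2d-1}=C^d$. By Minkowski's theorem, for large $C$ it
contains a lattice vector $v\ne0$, and we may assume $v\cdot\omega_0>0$. Let
$\sigma_1^2=Q\sigma^2/|v|$. Then $\sigma\ll\sigma_1\ll\delta$, and
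$\eta=v^\perp/|v|$ satisfies $|\eta|\le\sigma_1^2$ and
$|\gamma\cdot\eta|\ll\sigma_1^3$. The reduced function of $b$ is
\[
 \tilde b(u,\eta)=cu^3+\gamma\cdot\eta+O(u^4+|u||\eta|+|\eta|^2),\qquad c\ne0 .
\]
It changes sign on an interval $|u|\le C'\sigma_1$. At a zero in this interval,
$|\nabla_yb|\ll|\tilde b_u|\ll\sigma_1^2\ll\delta^2/|v|$.
\end{proof}

\begin{proposition}\label{word}
Fix $j\ge1$. For every sufficiently small $\delta$ there are a word $W$ with
$O_j(1)$ letters, a hyperplane with coordinates $(y,\eta)$, and a line $\ell_1$
almost orthogonal to it, such that the following holds with $K=1/\delta$ on a
ball of radius $\gg K^{-C}$ about $\ell_1$.

{\rm(i)} The partial products of $W$, their inverses and the reflection points
are tame, and all reflections take place at angles $\gg K^{-C}$.

{\rm(ii)} $W(y,\eta)=(y,\eta)+\delta^j(Y,N)$, where $Y,N$ are tame and
$K^{-C}\ll|N(\ell_1)|\ll1$.

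\noindent The implied constants depend on $j$, but the exponents do not.
\end{proposition}

\begin{proof}
\emph{Step 1: the grazing reflection.} The map which sends
$(x,\omega)\in\Sigma\times S$ to the line through $x$ in direction $\omega$ has
Jacobian $\omega\cdot\nu(x)$, so it has a fold at a regular pair. Hence each of
the two points where a nearby secant meets $\Sigma$ is a smooth function of the
line and of the square root of the tangency function, and $|\omega\cdot\nu|$ is
comparable to that square root. Let $U$ be the reflection at one of these points.
It turns the line about that point, in the direction $\nu$, through an angle
comparable to $|\omega\cdot\nu|$. At a tangent line the differential of the
tangency function is a multiple of $\nu\cdot\dot x$, so its Hamilton field
generates exactly this rotation. Consequently $V=w^{-1}Uw$ has on $\{b>0\}$ the
form
\begin{equation}\label{V}
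 V=\id+c\sqrt b\,(\nabla_\eta b,-\nabla_yb)+b\,E ,
\end{equation}
where $c\ne0$ is a smooth function of the line, and $E$ is a smooth function of
the line and of $\sqrt b$.

\emph{Step 2: rescaling.} Take $v$ and $\ell_v$ from Lemma~\ref{mink}. Use
coordinates centered at $\ell_v$, on a hyperplane orthogonal to $v$, which
converge to those at $\ell_0$ as $\delta\to0$. Put $\theta=\delta/|v|$, so that
$\theta\gg K^{-4d-1}$, and rescale by substituting $(\theta y,\theta^2\eta)$ for
$(y,\eta)$. Since $|\nabla_yb(\ell_v)|\ll\delta\theta$, we have
\[
 \theta^{-2}b\to b_0=\tfrac12By\cdot y+\gamma\cdot\eta\qquad(\delta\to0).
\]
By \eqref{V}, the rescaled $V$ converges on $\{b_0>0\}$ to
\[
 V_0(y,\eta)=\big(y+c\sqrt{b_0}\,\gamma,\ \ \eta-c\sqrt{b_0}\,By+b_0\,q\big),
\]
with constants $c\ne0$ and $q\in\R^n$. Being a limit of symplectic maps, $V_0$ is
a local diffeomorphism.

Let $\tau$ be the translation by $-v$. Before rescaling it keeps $\eta$ and adds
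$|v|\eta/\sqrt{1-|\eta|^2}$ to $y$. After rescaling,
\[
 \tau(y,\eta)=\big(y+\delta(\eta+o(1)),\ \eta\big).
\]

\emph{Step 3: commutators.} Define
\[
 W_1=V^{-1}\tau V,\qquad W_{k+1}=\tau^{-1}W_k^{-1}\tau W_k .
\]
By Taylor's formula, the commutator of $\id+\delta(X+o(1))$ and
$\id+\delta^k(X'+o(1))$ is $\id\pm\delta^{k+1}([X,X']+o(1))$. So, writing $X_H$
for the Hamilton field of $H$, we have locally on $\{b_0>0\}$
\begin{equation}\label{Wk}
 W_k=\id\pm\delta^k\big(X_{H_k}+o(1)\big),\qquad
 H_k=(\eta\cdot\nabla_y)^{k-1}H_1,
\end{equation}
where
\[
 H_1=\tfrac12\big|\eta-c\sqrt{b_0}\,By+b_0q\big|^2=F_1-c\sqrt{b_0}\,F_2 .
\]
Here $F_1$ is a polynomial and $F_2=(\eta+b_0q)\cdot By$. The polynomial $F_2$ is
not zero: if its cubic part vanishes, then $Bq=0$ and $F_2=\eta\cdot By$.

We claim that no $H_k$ vanishes identically on $\{b_0>0\}$. Otherwise $H_1$ is
locally a polynomial along each line $t\mapsto(y+t\eta,\eta)$. Then $\sqrt{b_0}$
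is a rational function along a generic such line, so the quadratic
$b_0(y+t\eta,\eta)$ has discriminant identically zero. But at $y=0$ its
discriminant is $-2(B\eta\cdot\eta)(\gamma\cdot\eta)$, which is not identically
zero. This proves the claim.

Since $H_{j+1}\not\equiv0$, there is a point with $b_0>0$ and $\nabla_yH_j\ne0$.
Let $\ell_1$ be the corresponding line, and $W=W_j$. Undoing the rescaling in
\eqref{Wk} gives (ii), with $|N(\ell_1)|\asymp\theta^2$.

For (i), note that $W$ is a product of $O_j(1)$ factors $\tau^{\pm1}$ and
$W_1^{\pm1}$. A product of such factors is $\id+O(\delta)$ in the rescaled
coordinates, with all derivatives. Any partial product of $W$ is such a product
followed by part of a single factor $W_1^{\pm1}$. The letters of that factor are
$\tau^{\pm1}$, the letters of the fixed words $w^{\pm1}$, and two reflections at
angles $\asymp\theta$. This gives (i), with exponents independent of $j$.
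\end{proof}

\section{The Restriction Lower Bound}

\begin{proof}[Proof of the Main Theorem]
Suppose that $\|\vp\|_{L^2(\Sigma)}\le\lambda^{-\ve}$, where we may assume
$\ve<1/(9d)$. Then $\kappa\ll h^\ve$. Let $A$ be a large constant, and $j$ a
large integer depending on $A$ and $\ve$. Apply Proposition~\ref{word} with
\[
 \delta=K^{-1}=h^{1/(j+A)},\qquad\text{so that}\quad\delta^j=hK^A .
\]
Below, the exponents $C$ are independent of $A$ and $j$, and the exponents $C_A$
are independent of $j$. For large $j$ the parameter $K^A$ is as small a power of
$\lambda$ as Section~\ref{sec:packets} requires. Let $\Omega$ be the ball of
Proposition~\ref{word}, with its radius halved. For $\ell=(y,\eta)\in\Omega$
write $\Phi(\ell)=\Phi(y,\omega,-i)$.

Follow the line $\ell$ through the word $W$. We move the base point to the next
reflection point by \eqref{flight}, apply Lemma~\ref{reflect} there, and
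continue. At a translation we translate the base point, and at the end we return
it to the hyperplane. At every stage $\Lambda_Z$ is the image of the initial
subspace under a tame symplectic matrix. Such a matrix moves a point of the
Siegel half-space by at most $C\log K+O(1)$, so $Z$ stays tame, with exponents
independent of $j$. Words preserve $d\ell$ and all the factors have modulus one,
so the errors simply add. We obtain
\begin{equation}\label{loop}
 \big\|\Phi(\ell)-\alpha\,e^{-is(\ell)/h}\,
 \Phi(y+\delta^jY,\omega_W,Z_W)\big\|_{L^2(\Omega)}\ll K^C\kappa .
\end{equation}
Here $\alpha$ is tame with $|\alpha|=1$, $\omega_W$ is the direction of $W\ell$,
and $s(\ell)$ is the total signed distance travelled along the lines. By the
first variation formula, in which the interior terms cancel,
\begin{equation}\label{ds}
 ds=(\eta+\delta^jN)\cdot d(y+\delta^jY)-\eta\cdot dy .
\end{equation}

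By Proposition~\ref{word}(ii), $(\omega_W,Z_W)$ differs from $(\omega,-i)$ by
$hK^A$ times a tame function. Also
\[
 e(\xi\cdot\delta^jY)=e^{iK^A\eta\cdot Y}\,e^{iK^A(\hat\xi-\omega)\cdot Y}.
\]
Comparing the sums term by term and using Lemma~\ref{orth}, we get
\[
 \big\|\Phi(y+\delta^jY,\omega_W,Z_W)-e^{iK^A\eta\cdot Y}\Phi(\ell)
 \big\|_{L^2(\Omega)}\ll K^{C_A}\sqrt h .
\]
With $\Theta=K^A\eta\cdot Y-s/h$, the relation \eqref{loop} becomes
\begin{equation}\label{mult}
 \int_\Omega|1-\alpha e^{i\Theta}|^2\,|\Phi(\ell)|^2\,d\ell\ll K^{C_A}\kappa .
\end{equation}
By \eqref{ds},
\[
 d\Theta=K^A\big(Y\cdot d\eta-N\cdot dy-\delta^jN\cdot dY\big).
\]
In particular $\alpha e^{i\Theta}$ is tame with respect to the parameter $K^A$.

Let $r=K^{-A}|N(\ell_1)|^{-1}$, so that $K^{-A}\ll r\ll K^{C-A}$. Fix $A$ so
large that the ball of radius $4r$ about $\ell_1=(y_1,\eta_1)$ lies in $\Omega$,
and that $\alpha$ and $N/|N(\ell_1)|$ vary by $O(1/K)$ on it. On this ball
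$r\nabla_y\Theta$ is then within $O(1/K)$ of a fixed unit vector. Hence
\[
 \int_{|y-y_1|\le r}|1-\alpha e^{i\Theta}|^2\,dy\gg r^n
 \qquad\text{whenever }|\eta-\eta_1|\le r .
\]
Apply \eqref{average} with $\Xi$ equal to $|1-\alpha e^{i\Theta}|^2$ times a bump
function on the ball. By Lemma~\ref{crowded} and Theorem~\ref{caps}, the left
side of \eqref{mult} is at least $c\,r^{2n}-O(K^{C_A}\kappa)$. Therefore
\[
 1\ll K^{C_A}\kappa\ll h^{\ve-C_A/(j+A)} .
\]
If $j>2C_A/\ve$, this is impossible for large $\lambda$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{nodal}]
We may assume that $\Sigma$ is a compact piece with nowhere vanishing curvature.
Put $t_0=\lambda^{-1-\ve}$, and suppose that every segment $x+[-t_0,t_0]\omega$,
$x\in\Sigma$, contains a zero of $\vp$. Then
\[
 |\vp(x)|^2\le t_0\int_{-t_0}^{t_0}|\partial_\omega\vp(x+t\omega)|^2\,dt
 \qquad(x\in\Sigma).
\]
The upper bound in \eqref{conj}, which is \cite[Theorem 1.1]{GZZ}, applies to the
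eigenfunctions $\partial_\omega\vp(\cdot+t\omega)$. It gives
$\|\vp\|_{L^2(\Sigma)}\ll t_0\lambda=\lambda^{-\ve}$, which for large $\lambda$
contradicts \eqref{main} with $\ve/2$ in place of $\ve$.
\end{proof}

\end{document}
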